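# Smooth type II blow-up at arbitrarily fast rates for the energy-supercritical NLS in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the focusing nonlinear Schrödinger equation in any dimension $d\ge3$ with any odd energy-supercritical power. We construct radial $H^\infty$ solutions that blow up by concentrating the ground state while all subcritical Sobolev norms stay bounded. Such type II blow-up was known only for $d\ge11$, above the Joseph–Lundgren exponent, and for smooth solutions only at quantized polynomial rates. Here any regular super-polynomial rate can be prescribed, so the blow-up rate has no upper bound. The solutions continue through the singularity with conserved mass and energy. Below the Joseph–Lundgren exponent this continuation is not unique.

## 1. Introduction

We study
$$\mathrm{NLS}(u):=iu_t+\Delta u+F(u)=0,\qquad F(u)=|u|^{p-1}u,\qquad x\in\mathbb R^d. \tag{1.1}$$
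Throughout, $d\ge3$ and $p>\frac{d+2}{d-2}$ is an odd integer. Put $\alpha=\frac2{p-1}$ and $s_c=\frac d2-\alpha>1$. Let $Q$ be the positive radial solution of $\Delta Q+Q^p=0$ with $Q(0)=1$, and let $Q_\lambda=\lambda^{-\alpha}Q(\cdot/\lambda)$. The Joseph–Lundgren exponent is
$$p_{JL}=\infty\quad(d\le10),\qquad p_{JL}=1+\frac4{d-4-2\sqrt{d-1}}\quad(d\ge11).$$
As in [MRR], a blow-up is of type II if all $H^s$ norms with $s<s_c$ remain bounded.

### Previous results

Merle, Raphaël and Rodnianski [MRR] constructed the first type II solutions of (1.1), for $d\ge11$ and odd $p>p_{JL}$ satisfying further technical conditions. Their solutions are smooth and concentrate $Q$ at a discrete sequence of polynomial rates. For $p>p_{JL}$ and under a nonresonance condition, Li [L1] obtained a continuum of polynomial rates in finite Sobolev regularity. Li [L2] then constructed multi-bubble solutions with the quantized rates in sufficiently high dimension.

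These works leave two basic questions open.

1. *Does type II blow-up exist for $p<p_{JL}$, in particular in dimensions $3$ to $10$?* All the constructions above use the positivity of $-\Delta-pQ^{p-1}$. For $p<p_{JL}$ this operator has infinitely many negative eigenvalues. For the radial heat equation, Matano and Merle [MM] excluded type II blow-up in this range.
2. *Are the rates of smooth solutions quantized?* In [MRR, Comment 5] the quantized rates are expected to be the building blocks of a classification. For another model, the Calogero–Moser derivative NLS, smooth single-bubble blow-up is either quantized or super-polynomial, and the existence of the second kind is posed as an open problem in [JKKK].

### New results

For (1.1), the answer to the first question is yes and the answer to the second is no.

Call a smooth positive function $\lambda$ on $0<|t|\le t_0$ **admissible** if $\lambda(t)\to0$ as $t\to0$, the function $\kappa=\lambda'/\lambda$ has the sign of $t$, and
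$$\kappa'=o(\kappa^2),\qquad \kappa^{(j)}=O(\lambda^{-\varepsilon})\quad\text{for all }j\ge0,\ \varepsilon>0. \tag{1.2}$$
Then $1/\kappa=o(|t|)$, so $\lambda$ vanishes faster than every power of $t$. Examples are $\exp(-|\log|t||^{1+a})$ and $\exp(-|t|^{-a})$ for any $a>0$, and $\exp(-e^{1/|t|})$.

**Theorem 1.** *Let $d\ge3$, let $p>\frac{d+2}{d-2}$ be odd, and let $\lambda$ be admissible. There are $T>0$, a real function $\theta\in C^\infty([-T,T])$, and a radial function $u$ with the following properties.*

*(a) $u$ is smooth and solves (1.1) on $([-T,T]\times\mathbb R^d)\setminus\{(0,0)\}$, and $u\in C([-T,T]\setminus\{0\};H^k)$ for every $k$.*

*(b) $u\in C([-T,T];H^s\cap L^{p+1})$ for every $s<s_c$. It solves (1.1) in distributions across $t=0$, and its mass and energy are constant.*

*(c) For every $k\ge0$, $u(t)$ is bounded in $H^k(|x|>\frac12)$, and*
$$\big|\nabla^k\big(u(t)-e^{i\theta(t)}Q_{\lambda(t)}\big)(x)\big|\le C_k(\lambda(t)+|x|)^{1-\alpha-k}\qquad(|x|\le1,\ t\ne0).$$
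*In particular $\|u(t)\|_{L^\infty}=\lambda(t)^{-\alpha}+O(1)$, and $u=e^{i\theta}\lambda^{-\alpha}(Q+\epsilon(t))(x/\lambda)$ with $\|\epsilon(t)\|_{\dot H^s}\to0$ as $t\to0$, for every $s>s_c$.*

Thus the $H^\infty$ datum $u(-T)$ produces type II blow-up at time $0$ with exactly the prescribed rate. The theorem covers, for example, the septic equation on $\mathbb R^3$, the quintic on $\mathbb R^4$ and the cubic on $\mathbb R^5$.

**Corollary 2.** *For every continuous $\Phi:(0,1]\to(0,\infty)$ there is an $H^\infty$ solution with type II blow-up at time $0$ and $\|u(t)\|_{L^\infty}\ge\Phi(|t|)$ for all small $t<0$.*

**Theorem 3.** *If moreover $p<p_{JL}$, then for small $T$ there is a continuum of solutions as in Theorem 1 that coincide for $t\le0$ and are pairwise different at every $t\in(0,T]$.*

So uniqueness fails in $C_t(H^s\cap L^{p+1})$ for every $s<s_c$, even for $H^\infty$ data and among solutions conserving mass and energy. The non-uniqueness results for NLS known to me concern much weaker classes of solutions [C, T].

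We treat one radial bubble. We make no claim about stability, several bubbles, or polynomial rates.

### Method

The tail of $Q_\lambda$ is close to the singular steady state $R=c|x|^{-\alpha}$. After a Fourier transform in time, the linearization at $R$ has only one solution that grows at spatial infinity, modulo bounded ones. This growth can be removed by adjusting the phase at the origin, which leaves $\lambda$ free. The resulting solution operator is not causal: it supplies the incoming radiation that drives the collapse. Sections 3 and 4 use it to build an approximate solution with error $O(\lambda^N)$ for every $N$.

Section 5 proves a Carleman estimate for the linearized flow that loses only a power of $\lambda$, despite the infinitely many unstable modes. By duality it gives an exact solution (Section 6). The unstable modes then give non-uniqueness (Section 7).

Prescribing the rate and correcting the profile by elliptic steps goes back to [KST] and, for Schrödinger equations, [P]. Our inner expansion is of the kind used there and in [MRR, L1, L2]. Coupling an inner and an outer problem by a fixed point is in the spirit of [DDW]. Deriving non-uniqueness from linear instability follows an idea from fluid mechanics [JS, ABC].

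## 2. Preliminaries

All functions are radial, $r=|x|$, and $D=r\partial_r$. Fix a smooth nonincreasing $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. A bound containing $\lambda^{0-}$ holds with $\lambda^{-\varepsilon}$ in its place for every $\varepsilon>0$. A function is *flat* if it and all its derivatives are $O(\lambda^N)$ for every $N$. Put
$$n=\tfrac{d-2}2,\quad \sigma=n-\alpha>0,\quad A=n^2-\sigma^2,\quad \mu=(p-1)A,\quad R=A^{\frac1{p-1}}r^{-\alpha},\quad W=Q^{p-1}.$$
Then $\Delta R+R^p=0$, and $p<p_{JL}$ is equivalent to $\sigma^2<\mu$. We use two classical facts [KS, §5]: $Q/R\to1$ at infinity, and $Q\le R$ if $\sigma^2\ge\mu$.

A direct computation gives
$$\mathrm{NLS}(Re^\phi)=r^{-2}Re^\phi\,\mathcal N(\phi),\qquad \mathcal N(\phi)=ir^2\phi_t+\mathcal A\phi+\mathcal Q(\phi), \tag{2.1}$$
where
$$\mathcal A\phi=D^2\phi+2\sigma D\phi+\mu\operatorname{Re}\phi,\qquad \mathcal Q(\phi)=(D\phi)^2+A\big(e^{(p-1)\operatorname{Re}\phi}-1\big)-\mu\operatorname{Re}\phi.$$
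In the variable $\log r$, the system $\mathcal Ae=0$ has one characteristic exponent $0$ and three with negative real part. So its forward propagator is bounded, and it stays bounded under integrable perturbations of the coefficients. In particular, if $(e,De)\to(i\theta,0)$ as $r\to0$ with $\theta$ real, then
$$|e(r)-i\theta|+|De(r)|\lesssim\int_0^r|\mathcal Ae(r')|\,\frac{dr'}{r'}. \tag{2.2}$$

The function $y=Q/R$ solves $D^2y+2\sigma Dy=A(y-y^p)$, so $(y,Dy)$ tends to the hyperbolic sink $(1,0)$. Hence $q=\log(Q/R)$ satisfies, for some $\gamma\in(0,1)$ and all $i\ge0$,
$$|D^iq(\rho)|\lesssim\rho^{-\gamma}\qquad(\rho\ge1). \tag{2.3}$$
Let $S^j$ be the class of smooth radial functions on $\mathbb R^d$ with $|\nabla^iv|\lesssim\langle\rho\rangle^{j-i}$ for all $i$. Then $W\in S^{-2}$, and both $Dq$ and $D(\rho^2W)$ belong to $S^{-\gamma}$.

**Lemma 2.1.** *Let $Hv=\Delta v+2\nabla\log Q\cdot\nabla v+(p-1)W\operatorname{Re}v$. If $j>0$ and $f\in S^{j-2}$, then the smooth radial solution $v=H^{-1}f$ with $v(0)=0$ belongs to $S^j$.*

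*Proof.* For $\rho\ge1$ the coefficients of $\rho^2H-\mathcal A$ are $O(\rho^{-\gamma})$. Variation of constants gives $|v|+|Dv|\lesssim\rho^j$. The equation gives the higher derivatives. ∎

**Lemma 2.2.** $\int(|\nabla b|^2-Wb^2)\gtrsim\int|\nabla b|^2$ *for real $b\in H^1$.*

*Proof.* The left side equals $\int Q^2|\nabla(b/Q)|^2$, and $Q\approx\langle x\rangle^{-\alpha}$. Since
$$\operatorname{div}(\langle x\rangle^{-2\alpha}x/|x|^2)\ge2\sigma\langle x\rangle^{-2\alpha}|x|^{-2},$$
the usual proof of Hardy's inequality bounds it below by $c\int b^2/|x|^2\gtrsim\int Wb^2$. The claim follows. ∎

We also use two standard estimates. For $d\ge3$ the operator $\langle x\rangle^{-1}\langle\nabla\rangle^{1/2}e^{it\Delta}$ is bounded from $L^2_x$ to $L^2_{t,x}$ [KY]. By duality and commutation with $\langle\nabla\rangle^s$,
$$\Big\|\int_0^te^{i(t-t')\Delta}f(t')\,dt'\Big\|_{H^{s+1/2}}\lesssim\|\langle x\rangle f\|_{L^2((0,t);H^s)}\qquad(s\in\mathbb R). \tag{2.4}$$
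Radial functions satisfy $r^{(d-1)/2}|u|\lesssim\|u\|_{H^1}$ for $r\ge1$ [S]. With Leibniz's rule and bilinear interpolation, this gives
$$\|\langle x\rangle uv\|_{H^s}\lesssim\|u\|_{H^s}\|v\|_{H^s}\qquad(s\ge d). \tag{2.5}$$

## 3. The outer problem

Put $\beta=\sigma+\frac12$, $\varpi(r)=\min(r,r^{-\sigma})$ and $\mathcal L=ir^2\partial_t+\mathcal A$. Let $\mathcal Y$ and $\mathcal X$ be the spaces of continuous, respectively $C^1$, maps from $r\in(0,\infty)$ to $H^1(\mathbb R_t)$, with norms
$$\|f\|_{\mathcal Y}=\sup_r\frac{\|f(r)\|_{H^1}}{\varpi(r)},\qquad \|\phi\|_{\mathcal X}=\sup_r\langle r\rangle^\beta\Big(\|\phi\|_{H^1}+\|\phi_r\|_{H^1}+\frac1r\|\operatorname{Re}\phi\|_{H^1}\Big).$$
Each $\phi\in\mathcal X$ has a purely imaginary limit $\phi(\cdot,0)\in H^1(\mathbb R)$.

Let $\zeta(t)=\chi(|t|)$, and let $\Pi$ be the Fourier multiplier $\chi(|\tau|/\tau_0)$ in time. By Bernstein's inequality, $\|\zeta\Pi\|_{H^1\to H^1}\lesssim\tau_0^{1/2}$. Fix $\tau_0$ so that this norm is at most $\frac14$.

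**Lemma 3.1.** *There is a bounded real-linear map $\mathcal G:\mathcal Y\to\mathcal X$, commuting with time translations, such that $\mathcal L\mathcal G=1-\Pi$.*

*Proof.* Take the Fourier transform in $t$ of the real and imaginary parts of $\mathcal L\phi=f$. Set
$$z=r|\tau|^{1/2},\qquad a=\widehat{\operatorname{Re}\phi},\qquad b=-i\operatorname{sgn}(\tau)\widehat{\operatorname{Im}\phi},$$
and define $f_1,f_2$ from $f$ in the same way. We obtain the real system
$$(D^2+2\sigma D+\mu)a+z^2b=f_1,\qquad (D^2+2\sigma D)b+z^2a=f_2. \tag{3.1}$$

*Homogeneous solutions.* There is an entire solution $Y_*=(-\sum_{k\ge0} a_kz^{4k+2},\ \sum_{k\ge0} b_kz^{4k})$, where
$$b_0=1,\qquad a_k=\frac{b_k}{(4k+2)(4k+2+2\sigma)+\mu},\qquad b_{k+1}=\frac{a_k}{(4k+4)(4k+4+2\sigma)}.$$
All these coefficients are positive, so $Y_*$ is unbounded.

For a homogeneous solution, $y_\pm=z^\beta(a\pm b)$ satisfy $y_\pm''\pm y_\pm=O(z^{-2})(y_+,y_-)$. This is an integrable perturbation of a constant system with the simple exponents $\pm i,\pm1$. By Levinson's theorem [CL, Ch. 3, Thm. 8.1], it has a basis asymptotic, together with first derivatives, to the corresponding exponential solutions. So the solutions of (3.1) that are bounded at infinity form a three-dimensional space $\mathcal V$. The solution $Y_*$ spans a complement and grows like $z^{-\beta}e^z$.

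*The Green function.* Given $z'>0$ and $e\in\mathbb R^2$, write the homogeneous solution with $(a,b)=0$ and $D(a,b)=e$ at $z'$ as $Y+cY_*$, with $Y\in\mathcal V$. Define
$$G(z,z')e=Y(z)\quad(z>z'),\qquad G(z,z')e=-cY_*(z)\quad(z<z').$$
Then $\int_0^\infty G(z,z')(f_1,f_2)(z')\,dz'/z'$ solves (3.1).

On $(0,1]$ the forward propagator of (3.1) is bounded, by Section 2. Combining this with Levinson's asymptotics on $[1,\infty)$ gives
$$|G|+\langle z\rangle^{-1}|DG|\lesssim\langle z\rangle^{-\beta}\langle z'\rangle^{\beta-1}e^{-(z'-z)_+}. \tag{3.2}$$
Let $G_1$ be the first row of $G$. For $z<z'$, the bounds for $G_1$ and $DG$ hold with an extra factor $\min(z^2,1)$, because the first component of $Y_*$ and $DY_*$ are $O(z^2)$.

*Bounds uniform in $|\tau|\ge\tau_0$.* For $r'<r$ we have $r'/r\le\langle z'\rangle/\langle z\rangle\lesssim\langle r'\rangle/\langle r\rangle$. Since $\beta-1=\sigma-\frac12$,
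$$|G|\lesssim\langle r\rangle^{-\beta}\langle r'\rangle^{\beta-1},\qquad |DG|\lesssim\Big(\frac{\langle r'\rangle}{\langle r\rangle}\Big)^\sigma\Big(\frac r{r'}\Big)^{1/2}.$$
For $r'>r$ the exponential in (3.2) absorbs any power of $\langle z'\rangle/\langle z\rangle$, so
$$|G|\lesssim\langle r\rangle^{-1},\qquad |G_1|+|DG|\lesssim(r/r')^2.$$
Integrate these bounds against $\varpi(r')\,dr'/r'$. For $r\le1$ we get $O(1)$ for $G$, and $O(r)$ for $G_1$ and $DG$. For $r\ge1$ we get $O(r^{-\beta})$ for $G$ and $O(r^{1-\beta})$ for $DG$.

Define $\mathcal Gf$ by applying the Green function to $(1-\Pi)f$. Minkowski's inequality and Plancherel's theorem finish the proof. ∎

We next cut off the tail of $R$. Fix an integer $k>\sigma/2$. Let $V=\sum_{j\le k}t^jV_j$ be the Taylor polynomial of the formal solution of (1.1) with datum $V_0=\chi R$. For $j\ge1$, $V_j$ is supported in $1\le r\le2$. So is $\mathrm{NLS}(V)$, which is $O(t^k)$. For large $r_0$ put
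$$U_0=r_0^{-\alpha}V(t/r_0^2,r/r_0)=R\vartheta,\qquad e_0=r^2R^{-1}\mathrm{NLS}(U_0).$$
Then $\vartheta=1$ for $r\le r_0$, $\vartheta=0$ for $r\ge2r_0$, and $\|\zeta e_0\|_{\mathcal Y}\lesssim r_0^{\sigma-2k}$. We use the ansatz
$$U^{\rm out}=U_0+R\,\Gamma(r,\phi),\qquad \Gamma(r,\phi)=\phi+\chi(r)(e^\phi-1-\phi).$$
It equals $Re^\phi$ for $r\le1$.

**Proposition 3.2.** *There are $r_0$ and $\varepsilon_0>0$ with the following property. Let $g$ be smooth for $r>0$ and supported in $\{|t|\le1,\ r\le\frac12\}$, with $\|g\|_{\mathcal Y}\le\varepsilon_0$. Then there is $\phi\in\mathcal X$, Lipschitz in $g$, with $\|\phi(\cdot,0)\|_{H^1}\le1$, such that for $|t|\le1$*
$$\mathcal N(\phi)=g\quad(r\le1),\qquad \mathrm{NLS}(U^{\rm out})=0\quad(r>\tfrac12).$$
*Moreover:*

*(i) If $|\partial_t^jg|\lesssim r$ for $j\le N+2$, then $\partial_t^j\phi\in\mathcal X$ for $j\le N$. In particular $\phi(\cdot,0)\in C^N$.*

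*(ii) If this holds for every $N$, then $\phi$ is smooth for $r>0$, $|t|\le1$, and every $\partial_t^jU^{\rm out}$ is bounded in every $H^k(r>\frac12)$ for $|t|\le1$.*

*Proof.* Since $\Gamma$ is holomorphic in $\phi$,
$$r^2(R\Gamma_\phi)^{-1}\mathrm{NLS}(U^{\rm out})=\mathcal L\phi+\widetilde{\mathcal Q}(\phi),$$
where $\widetilde{\mathcal Q}$ involves only $\phi$ and $\phi_r$. For $r\le1$, $\widetilde{\mathcal Q}=\mathcal Q$. For $1\le r\le2$ it is a real-analytic function of $(\phi,\phi_r)$ vanishing to second order at zero. For $r\ge2$,
$$\widetilde{\mathcal Q}(\phi)=e_0+A\big(F(\vartheta+\phi)-F(\vartheta)-F'(1)\phi\big).$$
The linear part of this expression is supported in $r\ge r_0$, where $r^{-\beta}\le r_0^{-1/2}\varpi$.

Since $H^1(\mathbb R)$ is an algebra, $\zeta\widetilde{\mathcal Q}$ is a smooth map from a small ball of $\mathcal X$ to $\mathcal Y$. Its value at $0$ is $O(r_0^{\sigma-2k})$, and its derivative is $O(r_0^{-1/2}+\|\phi\|_{\mathcal X})$. So for small $\varepsilon_0$ and large $r_0$, the right side of
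$$h=\zeta\Pi h+g-\zeta\widetilde{\mathcal Q}(\mathcal Gh) \tag{3.3}$$
is a $\frac12$-contraction of a small ball of $\mathcal Y$ into its interior. Let $h$ be the fixed point and $\phi=\mathcal Gh$. For $|t|\le1$ we have $\mathcal L\phi=(1-\Pi)h=g-\widetilde{\mathcal Q}(\phi)$, as required.

(i) We use the parameter trick of [A]. The translate $h(\cdot+s)$ is the unique small solution of (3.3) with $\zeta,\vartheta,e_0,g$ translated by $s$. That equation is $C^N$ in $(s,h)$. By the implicit function theorem, $s\mapsto h(\cdot+s)$ is $C^N$ with values in $\mathcal Y$.

(ii) Smoothness follows from (i) and the equation. The function $\psi=R\phi$ solves, for all $t\in\mathbb R$,
$$i\psi_t+\Delta\psi=f:=r^{-2}R\big((1-\Pi)h-\mu\operatorname{Re}\phi-A\phi\big).$$
For $r\ge2$,
$$\|\psi(r)\|_{H^1_t}+\|\psi_r(r)\|_{H^1_t}\lesssim r^{-(d-1)/2},\qquad \|f(r)\|_{H^1_t}\lesssim r^{-2-n}.$$
Integrate the mass identity on $2<|x|<r_1$ from $t=-\infty$. The two boundary fluxes are $O(1)$, and the source term is $O(\int_2^\infty r^{-3/2}dr)$. Letting $r_1\to\infty$, we find that $\psi$ is bounded in $L^2(r>2)$.

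The same argument applies to every $\partial_t^j\psi$, and the equation then bounds these functions in $H^2(r>2)$. For $r>2r_0$ and $|t|\le1$ we have $U^{\rm out}=\psi$ and $\Delta\psi=-i\psi_t-F(\psi)$. Radial $H^k(r>2r_0)$ is an algebra for $k\ge1$, so induction on $k$ gives (ii). ∎

## 4. An approximate solution with flat error

Put
$$\delta=\lambda^{\gamma/20},\qquad \ell=\delta^5,\qquad \rho=r/\lambda.$$
By (2.3), $\rho^{-\gamma}\le\delta\ell^2$ for $r\ge\ell$, and
$$|\partial_t^jD^i\,q(r/\lambda)|\lesssim\lambda^{0-}\delta r^2\qquad(r\ge\ell). \tag{4.1}$$

**Proposition 4.1.** *There are $T_0>0$, a smooth real $\theta$, and a radial $U$, smooth on $([-T_0,T_0]\times\mathbb R^d)\setminus\{(0,0)\}$, such that:*

*(i) $E=\mathrm{NLS}(U)$ is flat and supported in $r\le4\ell$.*

*(ii) For all $j,k$, $\partial_t^jU$ is bounded in $H^k(r>\frac12)$ and is $O(\lambda^{-C_{jk}})$ in $H^k(\mathbb R^d)$.*

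*(iii) For $r\le1$ and $t\neq0$, $U=e^{i\theta}Q_\lambda(1+V)$, where for all $k\ge0$*
$$|\nabla^kV|\lesssim(\lambda+r)^{1-k},\qquad |V|+|DV|\lesssim|\kappa|(\lambda+r)^2,\qquad |V_t|\lesssim\kappa^2(\lambda+r)^2.$$

*Proof.* The phase $\theta$ will be found as a fixed point in the closed unit ball $\mathcal B$ of $C([-1,1];\mathbb R)$. We state the estimates for $\theta\in\mathcal B\cap C^N$. For $N=0$ their constants are uniform on $\mathcal B$.

**Step 1: smoothing the phase.** Fix a real Schwartz function $\mathsf k$ with $\widehat{\mathsf k}=1$ near $0$. For small $t\ne0$ set
$$\Theta(t)=\int_{-1}^1\frac1{\delta(t)}\,\mathsf k\Big(\frac{t-s}{\delta(t)}\Big)\theta(s)\,ds.$$
Regard the integral as a function of $(t,\delta)$. Each derivative of order $j$ is $\delta^{-j}$ times a convolution at scale $\delta$, with a kernel whose moments of order less than $j$ vanish. All derivatives of $\delta(t)$ are bounded. So Taylor's formula gives
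$$|\Theta^{(j)}|\lesssim\delta^{-(j-N)_+}. \tag{4.2}$$
It also shows that $\Theta-\theta$ is flat if $\theta$ is smooth.

**Step 2: the inner solution.** For $U^{\rm in}=e^{i\Theta}Q_\lambda(1+v(t,\rho))$ we compute
$$\mathrm{NLS}(U^{\rm in})=e^{i\Theta}\lambda^{-2}Q_\lambda\big[Hv+W\mathcal P(v)+\lambda^2\mathcal D(1+v)\big].$$
Here
$$\mathcal D=i\partial_t|_\rho-i\kappa(\rho\partial_\rho+Dq)-\Theta',$$
and $\mathcal P(v)=F(1+v)-1-v-(p-1)\operatorname{Re}v$ is a polynomial vanishing to second order.

Insert the formal series $1+v=\sum_{k\ge0}\lambda^{2k}v_k$, with $v_0=1$, and determine $v_k$ by applying $H^{-1}$ at order $\lambda^{2k}$. Give $\kappa^{(j)}$ and $\Theta^{(j+1)}$ the weight $j+1$. By Lemma 2.1 and induction, $v_k$ is a finite sum of monomials of weight $k$ times fixed functions in $S^{2k}$. For example,
$$v_1=\Theta'H^{-1}1+\kappa H^{-1}(iDq).$$
Differentiating $\lambda^{2k}v_k$ in $t$ at fixed $x$ preserves this form and raises the weight by one. From now on, derivatives are taken in $(t,x)$. By (1.2) and (4.2),
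$$|\partial_t^j\nabla^i(\lambda^{2k}v_k)|\lesssim\lambda^{0-}(\lambda+r)^{2k-i}\delta^{-(k+j-N)_+}. \tag{4.3}$$
This remains true with a factor $\chi(\lambda/\lambda_k)$ inserted, uniformly in $\lambda_k>0$.

Take $N=0$, $r\le4\ell$, $k\ge2$ and $i,j\le k$. Then the right side of (4.3) is at most $C_k(\lambda+r)^{2-i}\delta^{8k-11}$, and $8k-11\ge k+3$. Choose $\lambda_k\downarrow0$, independently of $\theta$, so that $C_k\delta^3\le2^{-k}$ when $\lambda\le2\lambda_k$. Define
$$v=\lambda^2v_1+\sum_{k\ge2}\chi(\lambda/\lambda_k)\lambda^{2k}v_k.$$
The sum is locally finite for $t\ne0$. For $i,j\le k$, the corresponding derivative of its $k$-th term is at most $2^{-k}\delta^k(\lambda+r)^{2-i}$.

So $v$ has the formal series as its asymptotic expansion, with all derivatives. Truncating that series at order $K$ leaves in the equation only terms of weight greater than $K$, which are estimated as in (4.3). Consequently, on $r\le4\ell$,
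$$\mathrm{NLS}(U^{\rm in})\text{ is flat},\qquad |\partial_t^j\nabla^iv|\lesssim\lambda^{0-}(\lambda+r)^{2-i}\delta^{-(1+j-N)_+}. \tag{4.4}$$

**Step 3: the fixed point.** Write $U^{\rm in}=Re^{i\Theta+\Psi}$, with $\Psi=q(\rho)+\log(1+v)$. Define
$$\phi^\sharp=i\Theta+(1-\chi(r/\ell))\Psi,\qquad g=\chi(|t|/T_0)\,\chi(r/2\ell)\,\mathcal N(\phi^\sharp),$$
with $g=0$ at $t=0$. This function is smooth for $r>0$.

For $r\le\ell$ we have $\mathcal N(\phi^\sharp)=-r^2\Theta'$. For $\ell\le r\le4\ell$ we use (4.1) and (4.4). In a product, each further factor, or application of $r^2\partial_t$, costs at most $\lambda^{0-}r^2/\delta\lesssim1$. Also $1/T_0\lesssim1/|t|\lesssim\lambda^{0-}$ on the support. Hence
$$|\partial_t^jD^ig|\lesssim\lambda^{0-}r^2\delta^{-(1+j-N)_+}.$$
Since $r\le4\delta^5$ on the support of $g$,
$$|\partial_t^jg|\lesssim r\delta^{1/2}\qquad(j\le N+3). \tag{4.5}$$

Fix $T_0$ so small that $4\ell\le\frac12$, $|v|\le\frac12$ and $\|g\|_{\mathcal Y}\le\varepsilon_0$ for all $\theta\in\mathcal B$. Let $\phi$ be given by Proposition 3.2. The map
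$$\theta\mapsto-i\phi(\cdot,0)|_{[-1,1]}$$
sends $\mathcal B$ into a subset of $\mathcal B$ that is bounded in $H^1$, hence relatively compact. It is continuous: $g/r$ and $g_t/r$ depend continuously on $\theta$ in the sup norm away from $t=0$, and they are uniformly small near $t=0$ by (4.5). Schauder's theorem gives a fixed point $\theta$.

If $\theta\in C^N$, then (4.5) and Proposition 3.2(i) give $\theta\in C^{N+1}$. Hence $\theta$ is smooth, Proposition 3.2(ii) applies, and the estimates above hold for every $N$.

**Step 4: matching.** Let $|t|\le T_0$, $r\le4\ell$ and $e=\phi-\phi^\sharp$. Then
$$\mathcal Ae=-ir^2e_t-\big(\mathcal Q(\phi)-\mathcal Q(\phi^\sharp)\big)-(1-\chi(r/2\ell))\mathcal N(\phi^\sharp).$$
The last term is supported in $r\ge2\ell$, where $Re^{\phi^\sharp}=U^{\rm in}$, so it is flat. The middle term is $c_1De+c_2\operatorname{Re}e$, where $c_1,c_2$ and all their time derivatives are $O(r)$. Finally, $e(t,0)=i(\theta-\Theta)$ is flat.

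The functions
$$e_j(t)=\sup_{r\le4\ell}\ \sum_{i\le j}\big(|\partial_t^ie|+|\partial_t^iDe|\big)$$
are bounded. By (2.2) they satisfy $e_j\lesssim\ell e_{j+1}+O(\lambda^K)$ for every $K$. Iterating, $e_j=O(\lambda^K)$ for all $j$ and $K$. By the equation, $e$ is flat on $2\ell\le r\le4\ell$. Therefore
$$U=\chi(r/2\ell)\,U^{\rm in}+(1-\chi(r/2\ell))\,U^{\rm out}$$
satisfies (i).

**Step 5: bounds.** All derivatives of $\Theta$ are now bounded, and $|\kappa'|\lesssim\kappa^2$. The formula for $v_1$, and the bounds of Step 2 for $k\ge2$, give
$$|\partial_t^jD^iv|\lesssim|\kappa|^{1+j}(\lambda+r)^2,\qquad |\partial_t^jg|\lesssim|\kappa|^{1+j}r^2\qquad(j=0,1,\ r\le4\ell).$$
Together with (4.4), this proves (iii) for $r\le4\ell$.

For $r\le1$ we have $\mathcal A\phi=g-ir^2\phi_t-\mathcal Q(\phi)$. The last two terms and their time derivatives are $O(r^2)$. By (2.2),
$$|\partial_t^j(\phi-i\theta)|+|\partial_t^jD\phi|\lesssim|\kappa|^{1+j}r^2\qquad(j=0,1).$$
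The same equation gives $\partial_t^jD^i(\phi-i\theta)=O(r)$ for all $i,j$, by induction on $i$. For $4\ell\le r\le1$ we have $1+V=e^{\phi-i\theta-q(\rho)}$, so (4.1) completes the proof of (iii). These bounds and Proposition 3.2(ii) also give (ii). ∎

## 5. A Carleman estimate

We now work on $t>0$. Negative times are treated in the same way, using the symmetry $u(t)\mapsto\bar u(-t)$.

**The weight.** Let $h=\log(1/\lambda)$. Choose $h_j\ge j$, with $h_{j+1}\ge h_j+1$, such that $\|E\|_{H^d}\le\lambda^{2(j+1)}$ when $h\ge h_j$. Set
$$\Omega(h)=\int_0^h\Big(1+\sum_{j\ge1}\big(1-\chi(h'-h_j)\big)\Big)dh',\qquad \omega=e^{-\Omega(h)},\qquad m=\frac{\omega'}\omega=\kappa\,\Omega'(h).$$
Then $\Omega'\to\infty$, $\Omega'\le1+h$ and $\Omega''=O(1)$. So $\omega$ is increasing in $t$ and is $O(\lambda^N)$ for every $N$. For small $t$,
$$\|E\|_{H^d}\le\omega^2,\qquad \omega\ge e^{-h^2},\qquad \kappa=o(m),\qquad m\lesssim\lambda^{0-},\qquad m'/m=o(\kappa). \tag{5.1}$$

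**The linearized operator.** Identify $a+ib$ with $(a,b)$, and let $J(a,b)=(b,-a)$. With $y=e^{-i\theta}w$, the equation
$$iw_t+\Delta w+F'(U)w=f \tag{5.2}$$
becomes $Py=-ie^{-i\theta}f$, where
$$P=\partial_t-J\mathbb L,\qquad \mathbb L=\operatorname{diag}(L_+,L_-)+M,$$
$$L_+=-\Delta-pQ_\lambda^{p-1},\qquad L_-=-\Delta-Q_\lambda^{p-1}.$$
The matrix $M=\theta'-F'(e^{-i\theta}U)+F'(Q_\lambda)$ is real and symmetric. Proposition 4.1, the bound $Q_\lambda^{p-1}\lesssim(\lambda+r)^{-2}$, and radial decay for $r\ge1$ give
$$|M|\lesssim1+r^{-1},\qquad |M|+|DM|\lesssim\kappa,\qquad |M_t|\lesssim\kappa^2. \tag{5.3}$$

**Proposition 5.1.** *There is $T_1>0$ such that every radial $\psi\in C_c^\infty((0,T_1)\times\mathbb R^d)$ satisfies*
$$\|\lambda\omega\psi\|_{L^2_tH^1}\lesssim\|\lambda^{-2}\omega P\psi\|_{L^2_tH^1}.$$

*Proof.* Put $y=(a,b)=\omega\psi$ and $g=\omega P\psi$. Then
$$a_t=ma+L_-b+(My)_2+g_1,\qquad b_t=mb-L_+a-(My)_1+g_2. \tag{5.4}$$
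Unlabelled norms and brackets refer to real $L^2(\mathbb R^d)$. Define
$$\mathcal E=\|\nabla b\|^2+m\|y\|^2,\qquad \mathcal S=\lambda^{-1}\|y\|_{H^1}\|g\|_{H^1}.$$
We write $\mathrm{err}$ for any quantity that is $o(\kappa\mathcal E)+O(\mathcal S)$ as $t\to0$, uniformly in $\psi$. All terms below that contain $g$ are $O(\mathcal S)$, because $m,\kappa\lesssim\lambda^{0-}$.

**Step 1: multipliers.** For radial functions $f,k$ let
$$Z[f,k]=2f\,(D+n)-Df+k.$$
Its adjoint is $Z[f,k]^*=Z[-f,\,k-4f-4Df]$. Put $\tilde u=r^nu$ and
$$P_+=n^2-pr^2Q_\lambda^{p-1},\qquad P_-=n^2-r^2Q_\lambda^{p-1}.$$
Then $L_\pm u=r^{-n-2}(-D^2+P_\pm)\tilde u$. Normalize the sphere to have measure one. Integration by parts gives
$$\langle L_\pm u,Z[f,k]u\rangle=\int_0^\infty\Big(k(D\tilde u)^2+\big(kP_\pm-\tfrac12D^2k+\mathcal T_\pm f\big)\tilde u^2\Big)\frac{dr}r, \tag{5.5}$$
where
$$\mathcal T_\pm f=\tfrac12D^3f-2P_\pm Df-(DP_\pm)f.$$
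Note that $\int\tilde u^2\,dr/r=\|u/r\|^2$.

We use smooth $f,k$ with $|D^i(f,k)|\lesssim1$ and $|\partial_tD^i(f,k)|\lesssim\kappa$, and with $f$ supported in $r\lesssim m^{-1/2}$. For such a $Z$,
$$|\langle L_-u,Z^*u\rangle|\lesssim\|\nabla u\|^2,\qquad \|Z^*b\|\lesssim m^{-1/2}\mathcal E^{1/2}.$$
From (5.4),
$$\frac d{dt}\big(\kappa\langle b,Za\rangle\big)=\kappa\big(-\langle L_+a,Za\rangle+\langle L_-b,Z^*b\rangle+2m\langle Z^*b,a\rangle\big)+\mathrm{err}. \tag{5.6}$$
Indeed, the terms containing $\kappa'$, $Z_t$ or $M$ are $O(\kappa^2\mathcal E/m)$ by (5.3). For the term $\langle(My)_1,Za\rangle$, one first integrates by parts to remove the derivative from $a$.

**Step 2: $\nabla b$ controls $\mathcal E$.** We prove that, for small $T_1$,
$$\int\kappa\mathcal E\,dt\lesssim\int\big(\kappa\|\nabla b\|^2+\mathcal S\big)dt. \tag{5.7}$$

Let $\jmath=1-\chi(2r\sqrt m)$. By Hardy's inequality,
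$$\int\jmath\,(aL_-b-bL_+a)=\int a\big(2\nabla\jmath\cdot\nabla b+b\Delta\jmath+(p-1)\jmath\,Q_\lambda^{p-1}b\big)=O\big(\sqrt m\|a\|\|\nabla b\|\big).$$
Hence
$$\frac d{dt}\Big(\kappa\int\jmath|y|^2\Big)=2\kappa m\int\jmath|y|^2+O\big(\kappa\mathcal E^{1/2}\|\nabla b\|\big)+\mathrm{err}. \tag{5.8}$$
This controls $y$ on $r\ge m^{-1/2}$. On $r\le m^{-1/2}$, Hardy's inequality gives $m\int b^2\lesssim\|\nabla b\|^2$.

To control $a$ there, we construct $Z=Z[f,k]$, with both $f$ and $k$ supported in $r\le2m^{-1/2}$, such that
$$\langle L_+a,Za\rangle\ge c\,m\int_{r\le m^{-1/2}}a^2-Cm\int\jmath\,a^2. \tag{5.9}$$

If $\sigma^2>\mu$, then $L_+\ge(\sigma^2-\mu)r^{-2}$, because $Q\le R$. In this case take $f=0$ and $k=\chi(r\sqrt m)^2$.

If $\sigma^2\le\mu$, work first at $\lambda=1$ in the variable $s=\log\rho$. Let $k_0=\chi(\rho)$. Since $P_+\to n^2$ as $\rho\to0$, we can choose $\rho_0$ small and $C_0$ large so that $G_0=C_0\rho^2(1-\chi(\rho/\rho_0))$ satisfies
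$$k_0P_+-\tfrac12D^2k_0+G_0\ge\rho^2.$$
Let $K(s,s')$ solve $\partial_s^2K=P_+K$, with $K=0$ and $\partial_sK=1$ at $s=s'$. Products of solutions of this equation are annihilated by $\mathcal T_+$. Therefore
$$f_0(s)=\int_{-\infty}^sK(s,s')^2G_0(s')\,ds'$$
solves $\mathcal T_+f_0=G_0$, and it vanishes for $\rho\le\rho_0$.

As $s\to\infty$, $P_+$ converges exponentially to $\sigma^2-\mu\le0$. So $|K|+|\partial_sK|\lesssim e^{(s-s')/2}$ for $s\ge s'\ge\log\rho_0$, and $D^if_0=O(\rho^2)$ for all $i$. By (5.5), the pair
$$f=m\lambda^2f_0(r/\lambda)\,\chi(r\sqrt m),\qquad k=m\lambda^2k_0(r/\lambda)$$
satisfies (5.9), where $f_0$ is now read as a function of $\rho$.

In both cases $\|Z^*b\|\lesssim m^{-1/2}\|\nabla b\|$, by the support condition and Hardy's inequality. So the last two terms in the bracket of (5.6) are $O(\mathcal E^{1/2}\|\nabla b\|)$. Integrating (5.6) and (5.8) in time gives
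$$\int\kappa\mathcal E\,dt\lesssim\int\big(\kappa\mathcal E^{1/2}\|\nabla b\|+|\mathrm{err}|\big)dt.$$
This proves (5.7).

**Step 3: a modified energy.** Let $B=L_-+1$, which is uniformly coercive on $H^1$ by Lemma 2.2. Put
$$\xi=mB^{-1}a,\qquad c=b+\xi,\qquad \mathcal H=\langle\mathbb Ly,y\rangle+2m\langle a,b\rangle+2m^2\langle B^{-1}a,a\rangle.$$
Then $\|\xi\|_{H^1}\lesssim\|c\|_{H^1}+\mathcal E^{1/2}$. Differentiating with (5.4) gives
$$\begin{aligned}\mathcal H'={}&4m\langle ma+(\mathbb Ly)_2,c\rangle+\langle\mathbb L_ty,y\rangle-2\langle B_t\xi,\xi\rangle\\&+2m'\langle a,b\rangle+4\frac{m'}m\langle B\xi,\xi\rangle+O(\mathcal S).\end{aligned}$$

We estimate these terms. We have $ma+(\mathbb Ly)_2=Bc+(My)_2-b$. By (5.3) and Hardy's inequality,
$$m\,|\langle(My)_2-b,c\rangle|\lesssim m\|y\|\|c\|_{H^1}\le\sqrt m\,\|c\|_{H^1}\mathcal E^{1/2}.$$
Here $\mathcal E=o(\kappa\mathcal E)$, since $\kappa\to\infty$. The term $\langle M_ty,y\rangle$ is $O(\kappa^2\mathcal E/m)$. The two terms containing $m'$ are $o(\kappa)(\mathcal E+\|c\|_{H^1}^2)$.

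The terms containing $B_t=\partial_tL_-$ are $O(\kappa)(\|b\|_{\rm loc}^2+\|\xi\|_{\rm loc}^2)$, where
$$\|u\|_{\rm loc}=\|r^{-1}\langle r/\lambda\rangle^{-\gamma/2}u\|.$$
For a small fixed $\nu\in(0,\gamma/2)$, coercivity and Hardy's inequality give
$$\|r^{-\nu}\xi\|_{H^1}^2\lesssim\langle B(r^{-\nu}\xi),r^{-\nu}\xi\rangle-\nu^2\|r^{-1-\nu}\xi\|^2=\langle B\xi,r^{-2\nu}\xi\rangle\lesssim m\|a\|\,\|r^{-\nu}\xi\|_{H^1}.$$
Hence
$$\|\xi\|_{\rm loc}^2\lesssim\lambda^{2\nu}m^2\|a\|^2=o(\mathcal E),\qquad \|b\|_{\rm loc}^2\lesssim\|c\|_{H^1}^2+o(\mathcal E). \tag{5.10}$$
Since $\kappa=o(m)$, we conclude that, for some $c_0>0$,
$$\mathcal H'\ge c_0m\|c\|_{H^1}^2+\langle(\partial_tL_+)a,a\rangle+\mathrm{err}. \tag{5.11}$$

**Step 4: the indefinite term.** The term $\langle(\partial_tL_+)a,a\rangle$ has no sign when $p<p_{JL}$. We exchange it for a positive term by a truncated scaling identity.

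Let $\Lambda$ be a large constant, let $\eta=1-\chi(r\sqrt m/\Lambda)$, and take
$$Z=Z[\eta-1,\,4\eta+4D\eta],\qquad Z^*=Z[1-\eta,\,4].$$
Since $\partial_tP_+=-\kappa DP_+$, formula (5.5) gives $\langle(\partial_tL_+)a,a\rangle=\kappa\langle L_+a,Z[1,0]a\rangle$. The functions $\eta$ and $D\eta$ are nonnegative and supported where $r^{-2}\le m\Lambda^{-2}$. So (5.5) also gives, with $C$ independent of $\Lambda$,
$$\begin{gathered}\langle(\partial_tL_+)a,a\rangle+\kappa\langle L_+a,Za\rangle=\kappa\langle L_+a,Z[\eta,4\eta+4D\eta]a\rangle\ge-C\Lambda^{-2}\kappa\mathcal E,\\ \langle L_-b,Z^*b\rangle\ge4\langle L_-b,b\rangle-C\Lambda^{-2}\mathcal E-C\|b\|_{\rm loc}^2.\end{gathered} \tag{5.12}$$

It remains to treat the last term in the bracket of (5.6). Since $b=c-\xi$ and $ma=B\xi$,
$$m\langle Z^*b,a\rangle=m\langle Z^*c,a\rangle-\langle B\xi,Z^*\xi\rangle.$$
The first-order part of $Z^*$ contributes at most $C\Lambda\sqrt m\|\nabla c\|\|a\|$ to $m\langle Z^*c,a\rangle$. The zeroth-order part is multiplication by a function $k_*$ with $|k_*|+|Dk_*|\lesssim1$. It contributes $\langle k_*c,B\xi\rangle=O(\|c\|_{H^1}\|\xi\|_{H^1})$.

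The quadratic form $u\mapsto\langle Bu,Z^*u\rangle$ equals $\langle L_-u,Z^*u\rangle+O(\|u\|^2)$ and is bounded on $H^1$. Evaluating it at $\xi=c-b$, we obtain
$$m\langle Z^*b,a\rangle=-\langle L_-b,Z^*b\rangle+O_\Lambda\big(\|c\|_{H^1}^2+\|c\|_{H^1}\mathcal E^{1/2}\big)+o(\mathcal E).$$

Insert this in (5.6), subtract the result from (5.11), and use (5.10) and (5.12). The terms containing $c$ are absorbed by $c_0m\|c\|_{H^1}^2$ and $\mathrm{err}$, because $\kappa=o(m)$. We get
$$\frac d{dt}\big(\mathcal H-\kappa\langle b,Za\rangle\big)\ge4\kappa\langle L_-b,b\rangle-C\Lambda^{-2}\kappa\mathcal E+\mathrm{err}.$$
Integrate in time, and apply Lemma 2.2 and (5.7). Choosing first $\Lambda$ large and then $T_1$ small gives
$$\int\kappa\mathcal E\,dt\lesssim\int\mathcal S\,dt.$$

**Step 5: conclusion.** Since $\lambda^2Q_\lambda^{p-1}\le1$, (5.4) gives
$$\frac d{dt}\big(\lambda^2\langle a,b\rangle\big)=-\lambda^2\|\nabla a\|^2+O(\mathcal E+\mathcal S).$$
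Hence $\|\lambda y\|_{L^2H^1}^2\lesssim\int\mathcal S\,dt\le\|\lambda y\|_{L^2H^1}\|\lambda^{-2}g\|_{L^2H^1}$. ∎

## 6. The exact solution

**Lemma 6.1.** *For each $T\le T_1$ there is a real-linear solution operator $f\mapsto w=\mathcal Rf$ for (5.2) on $(0,T]$, acting on radial functions, such that for every integer $k\ge0$*
$$\sup_t\ \omega^{-3/4}\|\mathcal Rf\|_{H^k}\le C_k\sup_t\ \omega^{-5/4}\|f\|_{H^k}.$$
*The constants do not depend on $T$, and $\mathcal Rf$ is continuous in $H^k$ when the right side is finite. If it is finite for $k=0$ and $f=0$ on $(0,t_1)$, then $\|\mathcal Rf\|_{H^k}=O(\omega^{3/4})$ on $(0,t_1)$ for every $k$.*

*Proof.* The formal adjoint satisfies $P^*J=-JP$, so Proposition 5.1 also holds for $P^*$. Let $\tilde f=-ie^{-i\theta}f$. For test functions $\psi$, the functional
$$\lambda^{-2}\omega P^*\psi\mapsto\int\langle\tilde f,\psi\rangle\,dt$$
is therefore well defined and bounded on a subspace of $L^2((0,T);H^1_{\rm rad})$. Extend it by zero on the orthogonal complement. This gives a distributional solution $w$ of (5.2), linear in $f$, with
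$$\|\lambda^2\omega^{-1}w\|_{L^2H^{-1}}\lesssim\|\lambda^{-1}\omega^{-1}f\|_{L^2H^{-1}}.$$

By Proposition 4.1(ii) and (2.5), multiplication by $\langle x\rangle F'(U)$ has norm $O(\lambda^{-C_s})$ on each $H^s$. So the equation gives $w\in C([0,T];H^{-3})$, and the weighted bound forces $w(0)=0$. Thus
$$w(t)=-i\int_0^te^{i(t-t')\Delta}\big(f-F'(U)w\big)\,dt'.$$
Estimate the term $f$ in $L^1H^k$, and the other term by (2.4). Recall that $\omega$ is increasing and that $\lambda^{-C}\lesssim\omega^{-\varepsilon}$ for all $C,\varepsilon>0$. So each application of (2.4) gains half a derivative and loses an arbitrarily small power of $\omega$. After $2k+2$ applications we obtain the estimate.

The Duhamel formula uses $f$ only on $(0,t)$, which gives the last assertion. ∎

**Proof of Theorem 1.** Equip $C((0,T];H^d_{\rm rad})$ with the norm $\|w\|_*=\sup\omega^{-3/4}\|w\|_{H^d}$. Let $w_0$ be a solution of (5.2) with $f=0$ and $\|w_0\|_*\le\frac12$. For Theorem 1 one may take $w_0=0$. Consider
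$$w=w_0-\mathcal R\big(E+F(U+w)-F(U)-F'(U)w\big). \tag{6.1}$$
On the unit ball, the argument of $\mathcal R$ is $O(\omega^2+\lambda^{-C}\omega^{3/2})=o(\omega^{5/4})$ in $H^d$, with the corresponding Lipschitz bound. So for small $T$, (6.1) has a unique solution in this ball, and $u=U+w$ solves (1.1) on $(0,T]$.

Next we show that $w$ is flat. We have
$$w(t)=i\int_0^te^{i(t-t')\Delta}\big(E+F(U+w)-F(U)\big)\,dt'.$$
Suppose that $s\ge d$ and $\|w\|_{H^s}=O(\lambda^N)$ for all $N$. By (2.5), the same holds for $\langle x\rangle(F(U+w)-F(U))$. By (2.4), it then holds for $w$ in $H^{s+1/2}$. So it holds in every $H^s$ and, by the equation, for all time derivatives of $w$.

Repeat the construction for $t<0$, and put $w(0)=0$. Proposition 4.1 now gives (a) and the bounds in (c). Since $\alpha\le1$, we get $\|u\|_{L^\infty}=\lambda^{-\alpha}+O(1)$.

For the Sobolev norms, decompose the unit ball smoothly into the ball $r\lesssim\lambda$ and dyadic shells $r\sim2^{-j}\ge\lambda$. By (c), scaling and interpolation, the corresponding pieces of $u$ are $O(2^{-j(s_c-s)})$ in $\dot H^s$. The pieces of $u-e^{i\theta}Q_\lambda$ are $O(2^{-j(s_c+1-s)})$. Outside the unit ball, $u$ is bounded in every $H^k$, and the tail of $Q_\lambda$ is bounded in $\dot H^s$ for $s>s_c$.

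Summing, $u$ is bounded in $H^s$ for $s<s_c$, and $\|u-e^{i\theta}Q_\lambda\|_{\dot H^s}=o(\lambda^{s_c-s})$ for $s>s_c$. This completes (c).

Finally, $|u|\lesssim|x|^{-\alpha}$ near the origin, and $\alpha(p+1)=2+2\alpha<d$. By dominated convergence and Proposition 4.1(ii), $u$ is continuous at $t=0$ in $L^2\cap L^{p+1}$. By interpolation it is continuous in $H^s$ for every $s<s_c$, including $s=1$. So the equation and the two conservation laws extend across $t=0$. This is (b). ∎

**Proof of Corollary 2.** Enlarging $\Phi$, we may assume that it is nonincreasing, at least $1$, and unbounded. Put $c_k=1/\Phi(2^{-k-3})$, and define $\lambda=e^{-h}$ by
$$|t|=\mathsf T(h):=\sum_{k\ge0}2^{-k}e^{-c_kh}.$$
If $2^{-k-3}\le|t|\le2^{-k-2}$, then $\mathsf T(1/c_k)>|t|$. Hence $h>1/c_k\ge\Phi(|t|)$.

We have $|\kappa|=1/|\mathsf T'(h)|$ and $|\mathsf T^{(j)}|\le|\mathsf T'|$ for $j\ge1$. Since $c_k\to0$, we also have $\mathsf T''/\mathsf T'\to0$, and $|\mathsf T'|\gtrsim e^{-\varepsilon h}$ for every $\varepsilon>0$. Therefore $\kappa'=o(\kappa^2)$ and $\kappa^{(j)}=O(|\kappa|^{j+1})=O(\lambda^{0-})$, so $\lambda$ is admissible.

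Theorem 1 gives $\|u(t)\|_{L^\infty}\ge e^{\alpha\Phi(|t|)}-C\ge\Phi(|t|)$ for small $|t|$. ∎

## 7. Non-uniqueness

Assume $\sigma^2<\mu$. Let $\mathbb L_0=\operatorname{diag}(L_+,L_-)$ with $\lambda=1$, acting on radial $L^2$.

**Lemma 7.1.** *There are $\varrho>1$, $\varepsilon>0$ and $y_0\in L^2$ with the following property. For any real-linear operators $\mathcal M_j$ with $\|\mathcal M_j-e^{J\mathbb L_0}\|\le\varepsilon$, one has $\|\mathcal M_j\cdots\mathcal M_1y_0\|\gtrsim\varrho^j$.*

*Proof.* We first show that $e^{J\mathbb L_0}$ has spectral radius greater than $1$.

Since $P_+\to\sigma^2-\mu<0$ at infinity, the form of $L_+$ is negative on two radial test functions with disjoint supports. A combination $a_0$ of them satisfies $\langle L_+a_0,a_0\rangle<0$ and $\langle a_0,Q\rangle=0$. Integrating $(r^{d-1}Q^2(\xi_0/Q)')'=-r^{d-1}Qa_0$ gives $\xi_0\in C_c^\infty$ with $L_-\xi_0=a_0$.

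Choose $\nu>0$ so that the solution $(a,b)=e^{sJ\mathbb L_0}(a_0,\nu\xi_0)$ has conserved energy $\langle L_+a,a\rangle+\langle L_-b,b\rangle=0$. Put $\xi=\xi_0+\int_0^sb$, so that $a=L_-\xi$, and let $I=\langle L_-\xi,\xi\rangle$. Then
$$I'=2\langle L_-\xi,b\rangle=2\langle a,b\rangle,\qquad I''=4\langle L_-b,b\rangle.$$
By the Cauchy–Schwarz inequality, $II''\ge(I')^2$. So $I'/I\ge2\nu$ for $s\ge0$, and
$$\|(a,b)\|^2\ge I'\ge2\nu I(0)e^{2\nu s}.$$
Thus the spectral radius exceeds $1$.

Next, by Duhamel's formula,
$$e^{J\mathbb L_0}-e^{i\Delta}=\int_0^1e^{i(1-s)\Delta}\,iF'(Q)\,e^{sJ\mathbb L_0}\,ds.$$
This operator maps $L^2$ to $H^{1/2}$ by (2.4), so its high-frequency part has small norm. Its low-frequency part is compact, because $F'(Q)$ decays at infinity. Hence it is compact, and the spectrum of $e^{J\mathbb L_0}$ outside the unit disc is discrete.

Choose $\varrho>1$ below the spectral radius, with no spectrum on $|z|=\varrho$. Split $y=y^{\rm u}+y^{\rm s}$ according to the spectrum outside and inside this circle. In suitable equivalent norms, $e^{J\mathbb L_0}$ expands $y^{\rm u}$ by a factor greater than $\varrho$, and it has norm less than $\varrho$ on the second component. Every sufficiently close operator therefore preserves the cone $\|y^{\rm s}\|\le\|y^{\rm u}\|$ and expands $y^{\rm u}$ there by at least $\varrho$. Take any $y_0\ne0$ in this cone. ∎

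**Proof of Theorem 3.** Let $\mathcal R$ be the operator of Lemma 6.1 on $(0,T_1]$. Let $t_1>0$ be small, and put $\lambda_1=\lambda(t_1)$. On $[t_1,t_1+\lambda_1]$ we have $\lambda/\lambda_1=1+o(1)$ as $t_1\to0$, because $\lambda'\to0$. Also $\lambda_1^2\|M\|_{L^\infty}=o(1)$.

So in the variables $((t-t_1)/\lambda_1^2,\ x/\lambda_1)$, the equation $Py=0$ is an $o(1)$ bounded perturbation of $y_s=J\mathbb L_0y$. By Lemma 7.1, there is a solution $\tilde w$ of (5.2) with $f=0$ such that $\|\tilde w(t_1)\|_{L^2}=1$ and
$$\sup_{[t_1,t_1+\lambda_1]}\|\tilde w\|_{L^2}\gtrsim\varrho^{1/\lambda_1}. \tag{7.1}$$

Let $\eta(t)=1-\chi(1+(t-t_1)/\lambda_1^2)$ and $f=i\eta'\tilde w$. Then $f$ is supported in $[t_1,t_1+\lambda_1^2]$, and $\|f\|_{L^2}\lesssim\lambda_1^{-2}$. By Lemma 6.1 and (5.1),
$$\sup_t\|\mathcal Rf\|_{L^2}\lesssim\lambda_1^{-2}\exp\big(\tfrac54\log^2\lambda_1\big).$$
If $\mathcal Rf$ vanished on $(0,t_1)$, uniqueness for the linear Cauchy problem would give $\mathcal Rf=\eta\tilde w$. This contradicts (7.1) when $t_1$ is small.

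So the restriction $w_1$ of $\mathcal Rf$ to $(0,t_1)$ is a nonzero solution of the homogeneous equation, and $\|w_1\|_*<\infty$ by Lemma 6.1. By linear uniqueness, $w_1(t)\ne0$ for every $t$. Normalize it so that $\|w_1\|_*\le\frac12$.

Take $T<t_1$ small. For each $\varsigma\in[0,1]$, solve (6.1) on $(0,T]$ with $w_0=\varsigma w_1$, and keep the same solution for $t\le0$. Each resulting function has all the properties in Theorem 1.

If two of them agree at one positive time, they agree on $(0,T]$ by uniqueness of $H^d$ solutions. Then (6.1) gives $(\varsigma-\varsigma')w_1=0$, so $\varsigma=\varsigma'$. ∎
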